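\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}

\title{Liouville theorem and rigidity for the subcritical and critical biharmonic equation on complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the nonnegative \(C^4\) solutions of
\[\Delta^2u=u^\alpha\]
on complete non-compact \(n\)-manifolds with nonnegative Ricci curvature, for all \(\alpha>1\) with \((n-4)\alpha\leqslant n+4\). A nonzero solution exists only if \(n\geqslant5\), \(\alpha=\frac{n+4}{n-4}\) and the manifold is Euclidean, and it is then a standard bubble. Nothing is assumed about the sign of \(\Delta u\), the energy, the behavior at infinity, or the volume growth. The range of exponents is optimal. The proof rests on a \(P\)-function that is built from \(u\) and \(\Delta u\) alone and obeys a maximum principle.
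\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Throughout, \((M^n,g)\) is a Riemannian manifold without boundary, of dimension \(n\geqslant2\). It is complete, connected and non-compact, and \(\Ric\geqslant0\). Our subject is the equation
\begin{equation}\label{eq}
\Delta^2u=u^\alpha\quad\text{in }M,
\end{equation}
where \(\Delta\) is the Laplace--Beltrami operator. We determine all of its nonnegative solutions, up to and including the critical exponent.

\begin{theorem}\label{thm}
Let \(1<\alpha\leqslant\frac{n+4}{n-4}\) if \(n\geqslant5\), and \(1<\alpha<\infty\) if \(n\leqslant4\). Suppose that \(u\in C^4(M)\) is a nonnegative solution of \eqref{eq} and \(u\not\equiv0\). Then \(n\geqslant5\), \(\alpha=\frac{n+4}{n-4}\), \((M,g)\) is isometric to \(\R^n\), and
\begin{equation}\label{bubble}
u(x)=\big[n(n-4)(n^2-4)\big]^{\frac{n-4}{8}}\Big(\frac{\lambda}{1+\lambda^2|x-x_0|^2}\Big)^{\frac{n-4}{2}}
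\end{equation}
for some \(\lambda>0\) and \(x_0\in\R^n\).
\end{theorem}

The range of \(\alpha\) cannot be enlarged. For \(n\geqslant5\) and \(\alpha>\frac{n+4}{n-4}\) there are positive radial solutions in \(\R^n\) \cite{GG06}. For \(\alpha\leqslant1\), the solution of \(U''''=U^\alpha\) with \(U(0)=1\) and \(U'(0)=U''(0)=U'''(0)=0\) satisfies \(U\geqslant1\) and is global, so \(U(x_1)\) solves \eqref{eq} in \(\R^n\).

For the second-order equation \(-\Delta u=u^\alpha\), the corresponding questions are settled. Gidas--Spruck \cite{GS81} excluded positive solutions on \(M\) in the subcritical range, and Caffarelli--Gidas--Spruck \cite{CGS89} classified the critical solutions in \(\R^n\). Rigidity of \(M\) at the critical exponent was obtained in low dimensions, or under conditions at infinity, by Catino--Monticelli \cite{CM22}, Fogagnolo--Malchiodi--Mazzieri \cite{FMM23} and Ciraolo--Farina--Polvara \cite{CFP24}. He--Sun--Wang \cite{HSW26} recently removed these restrictions, also for the \(p\)-Laplacian.

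At fourth order, the case \(M=\R^n\), \(n\geqslant5\), of Theorem \ref{thm} is due to Lin \cite{Lin98}, who used moving planes. Two works on general \(M\) are closest to ours. Ma--Wu--Wu \cite{MWW25} proved non-existence for \(n\geqslant5\) and \(1<\alpha<\frac{n+4}{n-4}\), under the hypothesis \(\Delta u\leqslant0\). Li--Wu--Zhou \cite{LWZ26} proved rigidity at the critical exponent in two situations:
\begin{itemize}
\item \(n=5\) and \(\limsup_{x\to\infty}\Delta u(x)\leqslant0\);
\item \(n\geqslant5\) and \(u\) has finite energy or, more generally, \(\int_{B_R}u^{\frac{2n}{n-4}}\) is \(O(R^2)\) for \(n=5,6\) and \(O(R^{\frac n{n-1}})\) for \(n\geqslant7\).
\end{itemize}
Both papers integrate divergence identities of Obata type, as V\'etois \cite{Vet24} did on closed Einstein manifolds.

Theorem \ref{thm} removes all of these additional hypotheses. To treat the subcritical and critical cases together, we set
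\begin{equation}\label{N}
N=\frac{4(\alpha+1)}{\alpha-1}>4,\qquad\text{so that}\qquad\alpha=\frac{N+4}{N-4}.
\end{equation}
The assumption on \(\alpha\) says exactly that \(N\geqslant n\), and \(N=n\) is the critical case. The main new ingredient is that a positive multiple \(P\) of
\[
u^{-\frac{N-2}{N-4}}\Big(-\Delta u-\sqrt{\tfrac{(N-2)(N-4)}{N(N+2)}}\;u^{\frac N{N-4}}\Big)
\]
is a subsolution of a second-order operator with drift. It takes the place of the \(P\)-function of the second-order theory (see \cite{CFP24}), and we prove that it is constant. As in \cite{HSW26}, an upper bound on \(P\) is turned into a comparison with the distance function, and a lower barrier for superharmonic functions is used to exclude unboundedness. In place of the sup--inf inequality and the energy estimates of that paper, we follow a sequence of points along which \(P\) does not decrease and \(u\) decays at the rate of a bubble. We make no claim about \((-\Delta)^m\) with \(m\geqslant3\).

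We write \(B_R(x)\) for open geodesic balls, \(|B|\) for volume and \(\fint\) for averages. We fix \(o\in M\) and put \(\rho=1+d(o,\cdot)\). The following classical consequences of \(\Ric\geqslant0\) will be used. Their constants depend only on \(n\).
\begin{enumerate}
\item[(A)] \emph{Comparison.} For \(r=d(x,\cdot)\) we have, in the weak sense, \(\Delta r\leqslant\frac{n-1}r\) away from \(x\) and \(\Delta r^2\leqslant2n\) on \(M\). The ratio \(|B_R(x)|/R^n\) is nonincreasing in \(R\).
\item[(B)] \emph{Cutoff functions} \cite[Theorem 6.33]{CC96}. For all \(x\) and \(R\) there is \(\eta\in C_c^\infty(B_{2R}(x))\) with \(0\leqslant\eta\leqslant1\), \(\eta=1\) on \(B_R(x)\), and \(R|\nabla\eta|+R^2|\Delta\eta|\leqslant C\).
\item[(C)] \emph{Weak Harnack inequality.} There is \(\sigma=\sigma(n)\geqslant1\) such that \(\fint_{B_R(x)}h\leqslant Ch(x)\) whenever \(h\) is \(C^2\), nonnegative and superharmonic in \(B_{\sigma R}(x)\). This follows by Moser iteration from volume doubling and Buser's Poincar\'e inequality \cite{Bus82}; see \cite[Chapter 8]{BB11}.
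\end{enumerate}
If \(h\) is nonnegative and superharmonic in \(B_{2\sigma R}(x)\), then \(\int_{B_R(x)}(-\Delta h)\leqslant-\int h\Delta\eta\). Hence (A), (B) and (C) give
\begin{equation}\label{harnack}
\fint_{B_{2R}(x)}h+R^2\fint_{B_R(x)}(-\Delta h)\leqslant Ch(x).
\end{equation}

Section \ref{sec:sign} shows that \(\Delta u\leqslant0\) holds automatically. Section \ref{sec:estimate} improves this to a sharp pointwise inequality. Section \ref{sec:identity} contains the differential identity for \(P\), and Section \ref{sec:integral} the integral estimates that complete the proof.

\section{The sign of the Laplacian}\label{sec:sign}

In \(\R^n\) the inequality \(\Delta u\leqslant0\) is proved with spherical averages, which are not available on \(M\). We use \eqref{harnack} instead, at a point supplied by the following variant of the doubling lemma of Pol\'a\v cik--Quittner--Souplet \cite{PQS07}.

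\begin{lemma}\label{lem:pick}
Let \(F\) be continuous on \(M\) with \(F(x_0)>0\), and let \(A,\theta,\varepsilon>0\). Then there is \(y\in M\) such that \(F(y)\geqslant F(x_0)\) and
\[F\leqslant(1+\varepsilon)F(y)\quad\text{in }B_S(y),\qquad S=A\rho(y)F(y)^{-\theta}.\]
\end{lemma}

\begin{proof}
Otherwise we find inductively points \(x_{i+1}\) with \(F(x_{i+1})>(1+\varepsilon)F(x_i)\) and \(d(x_i,x_{i+1})<A\rho(x_i)F(x_i)^{-\theta}\). Then
\[\rho(x_{i+1})\leqslant\rho(x_i)\big(1+AF(x_0)^{-\theta}(1+\varepsilon)^{-i\theta}\big).\]
The product of these factors converges. By completeness the \(x_i\) stay in a compact set, which contradicts \(F(x_i)\to\infty\).
\end{proof}

\begin{proposition}\label{prop:sign}
Let \(\alpha>1\) be arbitrary. If \(u\in C^4(M)\) is nonnegative and \(\Delta^2u\geqslant u^\alpha\), then \(\Delta u\leqslant0\).
\end{proposition}

\begin{proof}
Suppose that \(F=\Delta u\) is positive somewhere. Apply Lemma \ref{lem:pick} with \(\theta=\frac{\alpha-1}{2\alpha+2}\), with \(\varepsilon\in(0,1)\) and \(A\) to be chosen. Put \(m=F(y)>0\) and \(R=Am^{-\theta}/(2\sigma)\). All balls in this proof are centered at \(y\), and \(c,C>0\) depend only on \(n\).

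The function \(h=(1+\varepsilon)m-\Delta u\) is nonnegative in \(B_{2\sigma R}\). It satisfies \(-\Delta h\geqslant u^\alpha\geqslant0\) and \(h(y)=\varepsilon m\). By \eqref{harnack},
\begin{equation}\label{sign1}
\fint_{B_{2R}}h+R^2\fint_{B_R}u^\alpha\leqslant C\varepsilon m.
\end{equation}
Let \(\eta\) be the cutoff function of (B) for \(B_{R/2}\subset B_R\). Since \(\Delta u\geqslant m-h\),
\[
CR^{-2}\int_{B_R}u\geqslant\int u\Delta\eta=\int\eta\Delta u\geqslant m|B_{R/2}|-\int_{B_{2R}}h\geqslant(1-C\varepsilon)m|B_{R/2}|.
\]
Fix \(\varepsilon=\varepsilon(n)\) so that \(C\varepsilon\leqslant\frac12\). Then \(\fint_{B_R}u\geqslant cmR^2\). Jensen's inequality and \eqref{sign1} give \((cmR^2)^\alpha\leqslant CmR^{-2}\), that is,
\[\Big(\frac A{2\sigma}\Big)^{2\alpha+2}=m^{\alpha-1}R^{2\alpha+2}\leqslant Cc^{-\alpha}.\]
This is false when \(A\) is large.
\end{proof}

From now on, \(u\) is as in Theorem \ref{thm}. By Proposition \ref{prop:sign} and the strong maximum principle, \(u>0\). By elliptic regularity, \(u\) is smooth.

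\section{A sharp estimate of the second derivatives}\label{sec:estimate}

Pointwise upper bounds for \(\Delta u\) containing a gradient term go back to Fazly--Wei--Xu \cite{FWX15} in \(\R^n\). On manifolds, assuming \(\Delta u\leqslant0\) and with \(n\) in place of \(N\), Proposition \ref{prop:J0} below is due to Ma--Wu--Wu \cite[Section 2]{MWW25}, and Proposition \ref{prop:J1} to Li--Wu--Zhou \cite[Section 2]{LWZ26}. We need them for real \(N\geqslant n\), so we give full proofs. The first follows the continuity method of \cite{MWW25}.

For a real number \(\nu>4\) and a positive smooth function \(v\), set
\begin{gather*}
J=v\Delta v-\frac\nu2|\nabla v|^2,\qquad Q=\frac2{\nu-4}\,v^{\frac{\nu+4}2}\Delta^2\big(v^{-\frac{\nu-4}2}\big),\\
\cL f=\Delta f-(\nu-2)\frac{\langle\nabla v,\nabla f\rangle}v,\qquad
\cE=|\nabla^2v|^2-\frac{(\Delta v)^2}\nu+\Ric(\nabla v,\nabla v).
\end{gather*}
If \(\nu=n\) and \(g\) is flat, then \(2(n-1)J\) and \(Q\) are the scalar curvature and the \(Q\)-curvature of \(v^{-2}g\). In that case the next identity is the usual formula for the \(Q\)-curvature, which underlies the maximum principle of Gursky--Malchiodi \cite{GM15}. For every real \(b\), the chain rule gives
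\begin{equation}\label{power}
-\Delta v^{-b}=b\,v^{-b-2}\Big(J+\big(\tfrac\nu2-b-1\big)|\nabla v|^2\Big).
\end{equation}

\begin{lemma}\label{lem:J}
We have
\begin{equation}\label{Jid}
-v^2\cL J=Q-\frac{\nu^2-4}{2\nu}J^2+2v^2\cE.
\end{equation}
\end{lemma}

\begin{proof}
Write \(G=|\nabla v|^2\). By \eqref{power} with \(b=\frac{\nu-4}2\),
\begin{equation}\label{Lapu}
-\Delta v^{-\frac{\nu-4}2}=\frac{\nu-4}2\,v^{-\frac\nu2}(J+G).
\end{equation}
Take the Laplacian once more, using \eqref{power} with \(b=\frac\nu2\). This gives
\begin{equation}\label{Q1}
-Q=v^2\Delta(J+G)-\nu v\langle\nabla v,\nabla(J+G)\rangle-\frac\nu2(J^2-G^2).
\end{equation}
Since \(v\Delta v=J+\frac\nu2G\), Bochner's formula reads
\begin{align*}
v^2\Delta G&=2v^2\cE+\frac2\nu\Big(J+\frac\nu2G\Big)^2+2v\Big\langle\nabla v,\nabla J+\frac\nu2\nabla G\Big\rangle-2\Big(J+\frac\nu2G\Big)G\\
&=2v^2\cE+\frac2\nu J^2-\frac\nu2G^2+2v\langle\nabla v,\nabla J\rangle+\nu v\langle\nabla v,\nabla G\rangle.
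\end{align*}
Substituting this into \eqref{Q1} yields \eqref{Jid}.
\end{proof}

Both estimates come from a standard cutoff argument of Bernstein and Cheng--Yau type.

\begin{lemma}\label{lem:bern}
Let \(Y\in C^2(M)\), let \(W\) be a continuous vector field, and let \(\beta,\delta>0\). If
\[\Delta Y+\langle W,\nabla Y\rangle\geqslant\delta Y\big(Y^\beta+|W|^2\big)\quad\text{on }\{Y>0\},\]
then \(Y\leqslant0\).
\end{lemma}

\begin{proof}
Suppose that \(Y(x)>0\). Let \(\eta\) be the cutoff function for \(B_R(x)\), and put \(\kappa=2/\beta\). At a maximum point of \(\eta^\kappa Y\) we have \(\nabla\log Y=-\kappa\nabla\log\eta\) and \(\Delta\log Y\leqslant-\kappa\Delta\log\eta\). At that point, therefore,
\[
\delta\big(Y^\beta+|W|^2\big)\leqslant\frac C{R^2\eta^2}+\frac{C|W|}{R\eta}\leqslant\frac{C'}{R^2\eta^2}+\delta|W|^2,
\]
with \(C,C'\) independent of \(R\). Hence \(Y(x)^\beta\leqslant\max(\eta^\kappa Y)^\beta\leqslant C'\delta^{-1}R^{-2}\). This is false for large \(R\).
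\end{proof}

\begin{proposition}\label{prop:J0}
We have \(\displaystyle\Delta u+\frac2{N-4}\frac{|\nabla u|^2}u\leqslant0\).
\end{proposition}

\begin{proof}
Let \(a_0\) be the largest number in \([0,\frac2{N-4}]\) such that \(u\Delta u+a_0|\nabla u|^2\leqslant0\) on \(M\). It exists by Proposition \ref{prop:sign}. Suppose that \(a_0<\frac2{N-4}\). For \(a\in(a_0,\frac2{N-4})\) put
\[\nu=4+\frac2a>N,\qquad v=u^{-a},\qquad X=\frac{\nabla v}v,\qquad Z=-\frac J{v^2},\qquad\tau=1-\frac{a_0}a\in(0,1].\]
By \eqref{Lapu},
\[Z=a\Big(\frac{\Delta u}u+a\frac{|\nabla u|^2}{u^2}\Big)\leqslant\tau|X|^2.\]
Insert \(J=-v^2Z\) into \eqref{Jid}. Since \(Q\geqslant0\) and \(\cL v^2=2J+(6-\nu)|\nabla v|^2\), we get
\[
\Delta Z+(6-\nu)\langle X,\nabla Z\rangle\geqslant\frac{2\cE}{v^2}+\Big(2-\frac{\nu^2-4}{2\nu}\Big)Z^2+(\nu-6)Z|X|^2.
\]
We have \(\cE\geqslant(\frac1N-\frac1\nu)(\Delta v)^2\) because \(n\leqslant N\), and \(\frac{\Delta v}v=\frac\nu2|X|^2-Z\geqslant\frac\nu4|X|^2\). On \(\{Z>0\}\), each of the last two terms above is at least \(-\frac\nu2\tau|X|^4\). Hence
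\begin{equation}\label{Zineq}
\Delta Z+(6-\nu)\langle X,\nabla Z\rangle\geqslant\nu\Big(\frac{\nu-N}{8N}-\tau\Big)|X|^4\quad\text{on }\{Z>0\}.
\end{equation}
The bracket is positive when \(a\) is close enough to \(a_0\). Indeed, if \(a_0=0\), then \(\tau=1\) and \(\nu\to\infty\) as \(a\downarrow a_0\). If \(a_0>0\), then \(\tau\to0\) and \(\nu\to4+\frac2{a_0}>N\).

Fix such an \(a\). As \(Z\leqslant|X|^2\), inequality \eqref{Zineq} allows us to apply Lemma \ref{lem:bern} with \(\beta=1\) and \(W=(6-\nu)X\). So \(Z\leqslant0\), contrary to the maximality of \(a_0\).
\end{proof}

For the rest of the paper we take \(\nu=N\) and
\begin{equation}\label{vw}
v=\gamma u^{-\frac2{N-4}},\qquad w=v^{-\frac{N-2}2},\qquad\gamma=\frac12\big[N(N-4)(N^2-4)\big]^{\frac14}.
\end{equation}
Then \(\cE\geqslant0\), and equation \eqref{eq} becomes
\begin{equation}\label{Qconst}
Q=\frac{2\gamma^4}{N-4}=\frac{N(N^2-4)}8.
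\end{equation}
By \eqref{Lapu}, Proposition \ref{prop:J0} says that \(J\geqslant0\). From \eqref{power} and the product rule,
\begin{equation}\label{w}
-\Delta w=\frac{N-2}2\,\frac J{v^2}\,w\geqslant0,\qquad\Delta(wf)=w\cL f+f\Delta w\quad\text{for all }f\in C^2(M).
\end{equation}

\begin{proposition}\label{prop:J1}
We have \(J\geqslant\frac N2\). Equivalently,
\[\Delta u+\frac2{N-4}\frac{|\nabla u|^2}u+\sqrt{\frac{N(N-4)}{N^2-4}}\;u^{\frac N{N-4}}\leqslant0.\]
\end{proposition}

\begin{proof}
By \eqref{Jid} and \eqref{Qconst}, \(-v^2\cL J\geqslant\frac{N^2-4}{2N}(\frac{N^2}4-J^2)\). So, by \eqref{w}, the function \(Y=w(\frac N2-J)\) satisfies
\[
\Delta Y\geqslant\frac Y{v^2}\Big[\frac{N^2-4}{2N}\Big(\frac N2+J\Big)-\frac{N-2}2J\Big]=\frac Y{v^2}\Big[\frac{N^2-4}4+\frac{N-2}NJ\Big].
\]
Since \(J\geqslant0\), we have \(Y\leqslant\frac N2w\). Thus \(v^{-2}=w^{\frac4{N-2}}\geqslant(2Y/N)^{\frac4{N-2}}\) on \(\{Y>0\}\). Lemma \ref{lem:bern}, with \(W=0\) and \(\beta=\frac4{N-2}\), gives \(Y\leqslant0\).
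\end{proof}

\section{The \(P\)-function and its differential identity}\label{sec:identity}

Define
\begin{equation}\label{P}
K=J-\frac N2\geqslant0,\qquad P=\frac{1+|\nabla v|^2+K}v>0.
\end{equation}
The definition of \(J\) then reads
\begin{equation}\label{Lapv}
\Delta v=\frac N2P-\frac{N-2}2\,\frac Kv.
\end{equation}
On the bubble \eqref{bubble} one has \(K=0\) and \(P=2\lambda\). Although \eqref{P} displays a gradient, \eqref{Lapu} shows that \(wP\) is a linear combination of \(\Delta u\) and \(u^{\frac N{N-4}}\). For this reason neither the Hessian nor the curvature appears in the following identity.

\begin{proposition}\label{prop:P}
We have
\begin{equation}\label{Pid}
\cL P=\frac{N-2}2\,\frac K{v^2}\Big(P+\frac Nv\Big)\geqslant0.
\end{equation}
\end{proposition}

\begin{proof}
Write \(G=|\nabla v|^2\), so that
\[wP=v^{-\frac N2}(J+G)-\frac{N-2}2v^{-\frac N2}.\]
By \eqref{Lapu}, the Laplacian of the first term is \(-Qv^{-\frac N2-2}\). Using \eqref{Qconst}, \eqref{power} and \eqref{w}, we find
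\begin{align*}
\Delta(wP)&=\frac{N-2}2\,v^{-\frac N2-2}\Big[-\frac{N(N+2)}4+\frac N2(J-G)\Big],\\
-P\Delta w&=\frac{N-2}2\,v^{-\frac N2-2}\,J\Big(J+G-\frac{N-2}2\Big).
\end{align*}
The left-hand sides add up to \(w\cL P\). Apart from the common factor, the right-hand sides add up to
\[
J^2+J-\frac{N(N+2)}4+\Big(J-\frac N2\Big)G=K\Big(J+\frac N2+1+G\Big)=K(vP+N).
\]
Dividing by \(w\) gives \eqref{Pid}.
\end{proof}

We record what an upper bound on \(P\) implies. For a constant \(\Lambda>0\), put
\begin{equation}\label{defs}
\ell=2\sqrt{\frac v\Lambda},\qquad k=\frac K{\Lambda v},\qquad h=w\Big(1-\frac P\Lambda\Big),\qquad D=2N-\Delta\ell^2.
\end{equation}

\begin{lemma}\label{lem:ineq}
At every point where \(P\leqslant\Lambda\),
\[
|\nabla\ell|\leqslant1,\qquad D=2N\Big(1-\frac P\Lambda\Big)+2(N-2)k\geqslant0,\qquad-\Delta h\geqslant2(N-2)\frac{wk^2}{\ell^2}.
\]
\end{lemma}

\begin{proof}
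The first statement follows from \(|\nabla v|^2\leqslant vP\), and the second from \eqref{Lapv}. By \eqref{w},
\[-\Delta h=\Big(1-\frac P\Lambda\Big)(-\Delta w)+\frac w\Lambda\cL P\geqslant\frac w\Lambda\cL P.\]
Since \(P\geqslant K/v\), identity \eqref{Pid} gives \(\cL P\geqslant\frac{N-2}2K^2v^{-3}=2(N-2)\Lambda k^2\ell^{-2}\).
\end{proof}

\section{Integral estimates and the proof of Theorem \ref{thm}}\label{sec:integral}

We keep the notation \eqref{defs} and fix \(L=16\cdot24^n\). The first two lemmas show that, around a point where \(P\) is almost maximal, \(\ell\) behaves like the distance from that point.

\begin{lemma}\label{lem:int1}
There is \(\varepsilon=\varepsilon(n,N)\in(0,1)\) with the following property. Let \(\Lambda>0\), \(y\in M\) and \(R=L\ell(y)\), and suppose that
\begin{equation}\label{almost}
P\leqslant\Lambda\quad\text{in }B_{4\sigma R}(y),\qquad P(y)\geqslant(1-\varepsilon)\Lambda.
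\end{equation}
Then \(\fint_{B_{2R}(y)}D\leqslant1/L\).
\end{lemma}

\begin{proof}
Here \(C\) depends only on \(n\) and \(N\). By Lemma \ref{lem:ineq}, \(h\) is nonnegative and superharmonic in \(B_{4\sigma R}(y)\). Also \(h(y)\leqslant\varepsilon w(y)\). So \eqref{harnack}, with radius \(2R\), and (A) give
\[
\fint_{B_{2R}(y)}w\Big(1-\frac P\Lambda+\frac{R^2k^2}{\ell^2}\Big)\leqslant C\varepsilon w(y).
\]
In \(B_{2R}(y)\) we have \(\ell\leqslant\ell(y)+2R\leqslant3R\). As \(w\) is a constant multiple of \(\ell^{2-N}\), we also have \(w\geqslant(3L)^{2-N}w(y)\) there. Therefore
\[\fint_{B_{2R}(y)}\Big(1-\frac P\Lambda+k^2\Big)\leqslant C\varepsilon.\]
The formula for \(D\) and the Cauchy--Schwarz inequality yield \(\fint_{B_{2R}(y)}D\leqslant C\sqrt\varepsilon\). Choose \(\varepsilon\) so that \(C\sqrt\varepsilon\leqslant1/L\).
\end{proof}

This value of \(\varepsilon\) is fixed from now on.

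\begin{lemma}\label{lem:int2}
Under \eqref{almost}, there is \(y'\) with \(d(y,y')=R\) such that
\[P(y')\geqslant P(y),\qquad\ell(y')\geqslant2\ell(y),\qquad d(y,y')\leqslant2\ell(y').\]
\end{lemma}

\begin{proof}
Let \(r=d(y,\cdot)\), \(B=B_{2R}(y)\) and \(\phi=(4R^2-r^2)_+\). Test the inequality \(\Delta r^2\leqslant2n\leqslant2N\) and the equation \(\Delta\ell^2=2N-D\) with \(\phi\). Since \(|\nabla\ell|\leqslant1\),
\[
4\int_Br^2\leqslant2N\int\phi,\qquad\int\phi\,(2N-D)=4\int_Br\ell\,\langle\nabla r,\nabla\ell\rangle\leqslant4\int_Br\ell.
\]
Combining these with Lemma \ref{lem:int1},
\[\fint_Br(r-\ell)\leqslant\frac14\fint_B\phi D\leqslant\frac{R^2}L.\]
The function \(\psi=\ell(y)+r-\ell\) is nonnegative in \(B\). Because \(\ell(y)=R/L\), it satisfies
\begin{equation}\label{psi}
\fint_Br\psi\leqslant\frac{3R^2}L.
\end{equation}

We claim that \(\ell\geqslant R/2\) on the sphere \(\{r=R\}\). Suppose that \(r(x)=R\) and \(\ell(x)<R/2\). In \(B_{R/8}(x)\subset B\) we then have \(r\geqslant\frac78R\) and \(\ell\leqslant\frac58R\), so \(r\psi\geqslant\frac7{32}R^2\geqslant\frac15R^2\). Since \(B\subset B_{3R}(x)\), (A) gives \(|B_{R/8}(x)|\geqslant24^{-n}|B|\). Now \eqref{psi} implies \(\frac15\cdot24^{-n}\leqslant3/L=\frac3{16}\cdot24^{-n}\), which is false. This proves the claim.

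The sphere \(\{r=R\}\) is nonempty and compact, because \(M\) is non-compact and complete. By \eqref{Pid} and the maximum principle, it contains a point \(y'\) with \(P(y')\geqslant P(y)\). By the claim, \(\ell(y')\geqslant R/2\geqslant2\ell(y)\).
\end{proof}

We shall iterate this lemma with a fixed \(\Lambda\), starting from a point \(y_0\) and setting \(y_{j+1}=y_j'\). As long as \eqref{almost} holds at each step, induction gives
\begin{equation}\label{chain}
P(y_j)\geqslant P(y_0),\qquad\ell(y_j)\geqslant2^j\ell(y_0),\qquad d(y_0,y_j)\leqslant4\ell(y_j).
\end{equation}
For the last inequality, note that \(4\ell(y_j)+2\ell(y_{j+1})\leqslant4\ell(y_{j+1})\). This growth of \(\ell\) will be compared with the usual barrier for superharmonic functions.

\begin{lemma}\label{lem:barrier}
If \(f\in C^2(M)\) is positive and superharmonic, then \(f\geqslant c\rho^{2-N}\) for some \(c>0\).
\end{lemma}

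\begin{proof}
Let \(r=d(o,\cdot)\) and \(c=\min_{\{r\leqslant1\}}f\). By (A) and \(N\geqslant n\), the function \(r^{2-N}\) is weakly subharmonic away from \(o\). Hence \(f\geqslant c(r^{2-N}-R^{2-N})\) on \(\{1\leqslant r\leqslant R\}\). Let \(R\to\infty\).
\end{proof}

\begin{lemma}\label{lem:bounded}
The function \(P\) is bounded on \(M\).
\end{lemma}

\begin{proof}
By \eqref{w} and Lemma \ref{lem:barrier}, \(\sqrt v\leqslant C_0\rho\) for some \(C_0>0\). Put \(A=16C_0(1+\sigma L)\), and suppose that \(P\geqslant A^2\) at some point. Lemma \ref{lem:pick}, with \(\theta=\frac12\), provides \(y_0\) such that \(P(y_0)\geqslant A^2\) and
\[
P\leqslant\Lambda:=(1+\varepsilon)P(y_0)\quad\text{in }B_S(y_0),\qquad S=\frac{A\rho(y_0)}{\sqrt{P(y_0)}}\leqslant\rho(y_0).
\]
In particular \(P(y_0)\geqslant(1-\varepsilon)\Lambda\). In \(B_S(y_0)\) we have \(\rho\leqslant2\rho(y_0)\), and so
\begin{equation}\label{ellsmall}
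\ell\leqslant\frac{4C_0\rho(y_0)}{\sqrt{P(y_0)}}=\frac S{4+4\sigma L}\quad\text{in }B_S(y_0).
\end{equation}
Suppose that \(y_j\in B_S(y_0)\) satisfies \eqref{chain}, as \(y_0\) does. By \eqref{ellsmall},
\[B_{4\sigma L\ell(y_j)}(y_j)\subset B_{(4+4\sigma L)\ell(y_j)}(y_0)\subset B_S(y_0).\]
Thus \eqref{almost} holds at \(y_j\), and Lemma \ref{lem:int2} produces \(y_{j+1}\in B_S(y_0)\) satisfying \eqref{chain}. The iteration never stops, so \(\ell(y_j)\to\infty\). This contradicts \eqref{ellsmall}. Hence \(P<A^2\) on \(M\).
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm}]
Take \(\Lambda=\sup_MP\), which is finite by Lemma \ref{lem:bounded}. By Lemma \ref{lem:ineq}, \(h=w(1-P/\Lambda)\) is nonnegative and superharmonic on all of \(M\).

We first show that \(h\equiv0\). Otherwise \(h>0\) by the strong maximum principle, and Lemma \ref{lem:barrier} gives \(h\geqslant c\rho^{2-N}\) with \(c>0\). Let \(0<\delta<\varepsilon\), and choose \(y_0\) with \(P(y_0)\geqslant(1-\delta)\Lambda\). Since \(P\leqslant\Lambda\) everywhere, Lemma \ref{lem:int2} can be applied indefinitely, and we obtain a sequence satisfying \eqref{chain}. For large \(j\) we have \(\rho(y_j)\leqslant\rho(y_0)+4\ell(y_j)\leqslant5\ell(y_j)\). Therefore
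\[
c\,\big(5\ell(y_j)\big)^{2-N}\leqslant h(y_j)\leqslant\delta w(y_j)=\delta\Big(\frac4\Lambda\Big)^{\frac{N-2}2}\ell(y_j)^{2-N}.
\]
The powers of \(\ell(y_j)\) cancel, and \(c\) and \(\Lambda\) do not depend on \(\delta\). A small \(\delta\) gives a contradiction.

So \(P\equiv\Lambda\), and \eqref{Pid} forces \(K\equiv0\). By \eqref{P} and \eqref{Lapv},
\[|\nabla v|^2=\Lambda v-1,\qquad\Delta v=\frac{N\Lambda}2.\]
Bochner's formula now gives
\[
\frac{N\Lambda^2}4=\frac12\Delta|\nabla v|^2=|\nabla^2v|^2+\Ric(\nabla v,\nabla v)\geqslant\frac{(\Delta v)^2}n=\frac Nn\cdot\frac{N\Lambda^2}4.
\]
Since \(N\geqslant n\), we conclude that \(N=n\) and \(\nabla^2v=\frac\Lambda2g\). In particular \(n\geqslant5\) and \(\alpha=\frac{n+4}{n-4}\), by \eqref{N}.

By Tashiro's theorem \cite{Tas65}, a complete connected manifold carrying a function whose Hessian is a nonzero constant multiple of the metric is isometric to \(\R^n\). Hence \(M=\R^n\) and \(v=\frac\Lambda4|x-x_0|^2+c_1\) for some \(x_0\) and \(c_1\). The relation \(|\nabla v|^2=\Lambda v-1\) gives \(c_1=1/\Lambda\). With \(\lambda=\Lambda/2\), this reads
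\[v=\frac{1+\lambda^2|x-x_0|^2}{2\lambda},\]
and \eqref{vw} turns it into \eqref{bubble}.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{BB11} A. Bj\"orn, J. Bj\"orn, \emph{Nonlinear Potential Theory on Metric Spaces}, EMS Tracts in Mathematics 17, European Mathematical Society, 2011.

\bibitem{Bus82} P. Buser, A note on the isoperimetric constant, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 15 (1982), 213--230.

\bibitem{CGS89} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989), 271--297.

\bibitem{CM22} G. Catino, D. D. Monticelli, Semilinear elliptic equations on manifolds with nonnegative Ricci curvature, arXiv:2203.03345.

\bibitem{CC96} J. Cheeger, T. H. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, \emph{Ann. of Math.} 144 (1996), 189--237.

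\bibitem{CFP24} G. Ciraolo, A. Farina, C. C. Polvara, Classification results, rigidity theorems and semilinear PDEs on Riemannian manifolds: a \(P\)-function approach, arXiv:2406.13699.

\bibitem{FWX15} M. Fazly, J. Wei, X. Xu, A pointwise inequality for the fourth-order Lane--Emden equation, \emph{Anal. PDE} 8 (2015), 1541--1563.

\bibitem{FMM23} M. Fogagnolo, A. Malchiodi, L. Mazzieri, A note on the critical Laplace equation and Ricci curvature, \emph{J. Geom. Anal.} 33 (2023), Paper No. 178.

\bibitem{GG06} F. Gazzola, H.-Ch. Grunau, Radial entire solutions for supercritical biharmonic equations, \emph{Math. Ann.} 334 (2006), 905--936.

\bibitem{GS81} B. Gidas, J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} 34 (1981), 525--598.

\bibitem{GM15} M. J. Gursky, A. Malchiodi, A strong maximum principle for the Paneitz operator and a non-local flow for the \(Q\)-curvature, \emph{J. Eur. Math. Soc.} 17 (2015), 2137--2173.

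\bibitem{HSW26} J. He, L. Sun, Y. Wang, Rigidity for the critical \(p\)-Laplace equation on Riemannian manifolds, arXiv:2612.13249.

\bibitem{LWZ26} H. Li, T. Wu, X. Zhou, Classification of solutions to a critical fourth-order equation on complete non-compact manifolds, arXiv:2609.07657.

\bibitem{Lin98} C.-S. Lin, A classification of solutions of a conformally invariant fourth order equation in \(\R^n\), \emph{Comment. Math. Helv.} 73 (1998), 206--231.

\bibitem{MWW25} X.-N. Ma, T. Wu, W. Wu, Liouville theorem of the subcritical biharmonic equation on complete manifolds, arXiv:2508.14497.

\bibitem{PQS07} P. Pol\'a\v cik, P. Quittner, P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. I: Elliptic equations and systems, \emph{Duke Math. J.} 139 (2007), 555--579.

\bibitem{Tas65} Y. Tashiro, Complete Riemannian manifolds and some vector fields, \emph{Trans. Amer. Math. Soc.} 117 (1965), 251--275.

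\bibitem{Vet24} J. V\'etois, Uniqueness of conformal metrics with constant \(Q\)-curvature on closed Einstein manifolds, \emph{Potential Anal.} 61 (2024), 485--500.

\end{thebibliography}

\end{document}
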